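\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{convention}[lemma]{Convention}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathsf J}
\newcommand{\Off}{\mathsf O}
\newcommand{\Nil}{\mathsf N}
\newcommand{\m}{\mathfrak m}
\newcommand{\su}{\mathfrak{su}(1,1)}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dt}[1]{\|#1\|_{\T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\let\epsilon\varepsilon

\begin{document}
\title{Rough homogenisation and the Figotin--Pastur law\\ for skew-shift potentials}
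\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Figotin--Pastur law for the Lyapunov exponent of weakly coupled Schr\"odinger operators over the skew-shift, for a class of smooth potentials. We also find open sets of analytic potentials for which, at all small couplings, the exponent is positive and close to that of the Anderson model at every energy away from the centre and the edges of the band. The pure cosine potential is not covered. The main tool is a rough path lift of quadratic Weyl sums, which allows a multi-scale induction to start at the diffusive scale.
\end{abstract}

{\scriptsize {\it keywords:} skew-shift, Lyapunov exponent, weak coupling, Weyl sums, rough paths, multi-scale analysis}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The skew-shift with frequency $\omega$ is the map $T(x,y)=(x+y,y+\omega)$ of $\T^2=\R^2/\Z^2$. The first coordinate of $T^n(x,y)$ is
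$$\phi_n=x+ny+\tbinom n2\omega .$$
Write $e(t)=e^{2\pi it}$. Under Lebesgue measure the variables $e(\phi_n)$ are orthonormal, so they have the covariance of white noise. Yet $T$ has zero entropy and is not even weakly mixing. This makes it a standard test of how little randomness a medium needs in order to act on waves as a random one does.

For a real function $f$ on $\T^2$ and $p\in\T^2$, consider the operator
$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda f(T^np)\psi_n,\qquad \psi\in\ell^2(\Z),$$
and let $L(E,\lambda f)$ be the Lyapunov exponent of its transfer matrices at the energy $E=2\cos\pi\beta$, $0<\beta<1$. A centred stationary potential with spectral density $\sigma$ obeys the \emph{Figotin--Pastur law} at $E$ if
\begin{equation}\label{FP}
\lim_{\lambda\to0}\frac{L(E,\lambda f)}{\lambda^2}=\frac{\sigma(\beta)}{8\sin^2\pi\beta}.
\end{equation}
For independent variables of variance one the right hand side is $\frac1{2(4-E^2)}$. Away from $E=0,\pm2$ the law is known for independent potentials \cite{PF} and for potentials generated by hyperbolic maps \cite{CS,BS}. These proofs rest on mixing.

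For the skew-shift, and above all for $f=2\cos2\pi x$, it has long been conjectured that the exponent is positive at every coupling and of order $\lambda^2$ at weak coupling, see \cite{GF}, \cite[Chapter 15]{B05} and \cite{HLS2}. Positivity at large coupling is known \cite{He,BGS}. At small coupling, Bourgain proved positivity for most energies, and the existence of point spectrum, for sets of frequencies that depend on $\lambda$ \cite{B00,B02}. Kr\"uger treated skew-shifts of high dimension \cite{K1}. He also showed that the Verblunsky coefficients $\lambda e(\phi_n)$ give an exactly solvable model on the unit circle \cite{K2}, and derived from it a Schr\"odinger operator with positive exponent near the centre of the band \cite{K3}. Han, Lemm and Schlag reduced positivity to finite-size conditions \cite{HLS1} and gave perturbative evidence for the $\lambda^2$ law \cite{HLS2}. Recently, localisation at all couplings, for almost every frequency, was proved for the tangent potential of the kicked rotor \cite{SW} and for a quadratic skew-shift model in \cite{Q}. As far as we know, (\ref{FP}) has not been established with a positive limit for any skew-shift potential, even at a single energy.

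We show that the skew-shift does produce this law. A \emph{filter} is a complex sequence $d$ with $|d|_*=\sum_j|d_j|e^{2\sqrt{|j|}}<\infty$. Set
$$\hat d(\xi)=\sum_jd_je(j\xi),\qquad W_d=2\Re\sum_jd_je(\phi_j),\qquad f_d=W_d\circ T-W_d .$$
The function $f_d$, which also depends on $\omega$, is smooth. It is a trigonometric polynomial when $d$ has finite support. Its spectral density is
$$\sigma(\xi)=4\sin^2(\pi\xi)\,\big(|\hat d(\xi)|^2+|\hat d(-\xi)|^2\big).$$
For $\ell\ge1$ and a function $g=\sum\hat g(m,j)e(mx+jy)$ we define
$$\|g\|_\ell=\sum_{m,j}|\hat g(m,j)|\,e^{|m|+\sqrt{|j|/\ell}},\qquad \bar g(y)=\int_\T g(x,y)\,dx,\qquad g^\circ=g-\bar g .$$
The frequencies are taken from
$$\D(\kappa,\ell)=\Big\{\omega:\ \dt{h\omega}\ge\frac\kappa{\Omega_\ell(h)}\ \text{ for all integers }h\ge1\Big\},\qquad
\Omega_\ell(t)=t\max\Big(\frac t\ell,\frac\ell t\Big)^{1/5}.$$
If $\omega$ is of bounded type, for example the golden mean, then it lies in $\D(\kappa,\ell)$ for some $\kappa>0$ and all $\ell$. For each $\ell$ the complement of $\D(\kappa,\ell)$ in $\T$ has measure at most $2\kappa\sum_h\Omega_\ell(h)^{-1}\le22\kappa$.

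\begin{main}\label{thmA}\
\begin{enumerate}
\item Let $\omega$ be of bounded type, let $d$ be a filter, and let $\beta\in(0,1)\setminus(\Z+\omega\Z)$. If exactly one of $\hat d(\beta)$, $\hat d(-\beta)$ vanishes, then (\ref{FP}) holds for $f=f_d$, and the limit is positive.
\item Let $\kappa,\delta\in(0,1)$. There are a finitely supported filter $d$ and $\eta,\lambda_0>0$ with the following property. Suppose that $0<\lambda\le\lambda_0$, that $\omega\in\D(\kappa,\lambda^{-2})$, and that $f$ is real with $\bar f=0$ and $\|f-f_d\|_1\le\eta$. Then, for every $E$ with $\delta\le|E|\le2-\delta$,
$$(1-\delta)\frac{\lambda^2}{2(4-E^2)}\le L(E,\lambda f)\le(1+\delta)\frac{\lambda^2}{2(4-E^2)} .$$
\end{enumerate}
\end{main}

Here are two examples, with $\omega$ of bounded type. First let $\hat d(\xi)=\exp(-1/\sin^22\pi\xi)$ on $(0,\frac12)$ and $\hat d=0$ on $[-\frac12,0]$. This defines a filter, since $d_j=O(e^{-c|j|^{2/3}})$. It gives one smooth potential that obeys (\ref{FP}) at all but countably many energies in $(-2,2)$. Next let
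\begin{equation}\label{example}
W(x,y)=2\cos2\pi x+2\sin2\pi(x+y),\qquad f=W\circ T-W .
\end{equation}
Then $L(\sqrt2,\lambda f)\sim2\lambda^2$. Moreover, for all small $\lambda$, $L(E,\lambda f)\ge\lambda^2$ on a neighbourhood of $\sqrt2$ that does not depend on $\lambda$, see Remark \ref{rem-example}.

Part 2 has no exceptional energies, so it is not a statement about spectral gaps. Indeed $H$ differs from the free operator by $O(\lambda)$ in norm, so the two energy intervals carry a fraction $1-O(\sqrt\delta)-o(1)$ of the density of states. By the Ishii--Pastur theorem \cite{PF} they contain no absolutely continuous spectrum, for almost every $p$. We make no claim about localisation or the absence of gaps, and the theorem does not apply to $f=2\cos2\pi x$.

Our starting point is the method of Gehringer and Li \cite{GL} for homogenisation in a noise that is not strongly mixing, which builds on \cite{Ly,KM}. One controls the rescaled driver together with its iterated integrals, and the continuity theorem for rough differential equations then controls the solutions. Here the solutions are the transfer matrices over $\lambda^{-2}$ steps, and the driver consists of quadratic Weyl sums. The effective equation is driven by a single Weyl sum and is Kr\"uger's solvable model. The continuity theorem only covers bounded intervals of rescaled time, whereas $L$ concerns infinite time. The next theorem closes this gap. In it,
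$$\J=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad \Off(z)=\begin{pmatrix}0&z\\ z^*&0\end{pmatrix},\qquad
\tn Z=\ell^{1/2}\|Z^\circ\|_\ell+\ell\,\|\bar Z\|_\ell .$$

\begin{main}[Stability of the effective exponent]\label{thmB}
For $\kappa,\delta\in(0,1)$ there is $\epsilon>0$ such that the following holds. Let $\mu\in\mathbb C$ with $0<|\mu|\le\epsilon$, let $\ell=\lfloor|\mu|^{-2}\rfloor$, $\omega\in\D(\kappa,\ell)$ and $\vartheta\in\R$. If $Z:\T^2\to\su$ satisfies $\tn Z\le\epsilon$, then the cocycle
$$A=e^{\vartheta\J}\exp\big(\Off(\mu e(x))+Z\big)$$
over $T$ satisfies $\big|L(A)-\frac12|\mu|^2\big|\le\frac\delta2|\mu|^2$.
\end{main}

The point is that $\epsilon$ does not depend on $\mu$, so the perturbation may be a fixed fraction of the main term. The lift is constructed in \S\ref{sec-weyl}. Its first level goes back to Hardy and Littlewood \cite{HL}. Limit theorems for Weyl sums with random frequency, and for their rough path lifts, are in \cite{CM,CSe}; we need bounds that hold at every phase. The induction in \S\ref{sec-step} follows Bourgain, Goldstein and Schlag \cite{BGS}, with the Fourier truncation used by Klein \cite{Kl} for Gevrey potentials. What is new is that it runs in units of $\ell$ steps, with constants independent of $\ell$. This needs the equidistribution estimate of \S\ref{sec-equi}, which is in the spirit of \cite{FF}. Theorem \ref{thmA} is deduced in \S\ref{sec-main}.

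\subsection*{Notation}
\begin{itemize}
\item $\dt t$ is the distance from $t$ to $\Z$.
\item $z^*$ is the complex conjugate of $z$. A bar always denotes the mean in $x$.
\item $|\cdot|$ is the operator norm of a matrix, the Lebesgue measure of a set, or the cardinality of an interval of integers.
\item $\int F$ is the integral of $F$ over $\T^2$.
\item $a\lesssim b$ means $a\le Cb$. The dependence of the constants is specified in each section.
\item $\rho=\frac1{50}$.
\end{itemize}

\section{Preliminaries}

\subsection{Cocycles}
For a matrix function $A$ on $\T^2$ let $A_n(p)=A(T^{n-1}p)\cdots A(p)$. If $A$ is continuous with values in $SU(1,1)$, set
$$F_n=\log|A_n|\ge0,\qquad L(A)=\lim_{n\to\infty}\frac1n\int F_n .$$
An element of $SU(1,1)$ with first row $(a,b)$ has $|a|^2-|b|^2=1$. Both it and its inverse have norm $|a|+|b|\in[|a|,2|a|]$. The Lie algebra $\su$ consists of the matrices $t\J+\Off(z)$ with $t$ real. We have
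\begin{equation}\label{lie}
[\J,\Off(z)]=\Off(2iz),\qquad [\Off(z),\Off(z')]\in\R\J,\qquad e^{-\pi\beta\J}\Off(z)e^{\pi\beta\J}=\Off(e(-\beta)z).
\end{equation}
Let $E=2\cos\pi\beta$ and $\Nil=\J+\Off(i)$, so that $\Nil^2=0$. Conjugating the transfer matrix $\left(\begin{smallmatrix}E-\lambda f&-1\\1&0\end{smallmatrix}\right)$ by $\left(\begin{smallmatrix}1&1\\e^{-i\pi\beta}&e^{i\pi\beta}\end{smallmatrix}\right)$ gives
\begin{equation}\label{schr}
L(E,\lambda f)=L\big(e^{\pi\beta\J}e^{\nu f\Nil}\big),\qquad \nu=\frac\lambda{2\sin\pi\beta}.
\end{equation}
The substitution $\psi_n\mapsto(-1)^n\psi_n$ gives
\begin{equation}\label{sym}
L(E,\lambda f)=L(-E,-\lambda f).
\end{equation}

\subsection{The avalanche principle and Cartan's estimate}
The first lemma is \cite[Proposition 2.2]{GS}, transferred from $SL_2(\R)$ by a unitary conjugation. In this subsection the constants are absolute.

\begin{lemma}\label{AP}
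Let $B_1,\dots,B_M\in SU(1,1)$ satisfy $|B_t|\ge\Lambda>M$ and $\log|B_{t+1}|+\log|B_t|-\log|B_{t+1}B_t|<\frac12\log\Lambda$ for all $t$. Then
$$\Big|\log|B_M\cdots B_1|+\sum_{t=2}^{M-1}\log|B_t|-\sum_{t=1}^{M-1}\log|B_{t+1}B_t|\Big|\le\frac{CM}\Lambda .$$
\end{lemma}

\begin{lemma}\label{cartan}
Let $\mathcal Q$ be a real interval or square of side $s$, and let $p_0\in\mathcal Q$. Let $u\le B$ be plurisubharmonic on the complex ball of radius $4s$ about $p_0$, with $u(p_0)\ge B-\Delta$, where $\Delta>0$. Then $|\{p\in\mathcal Q:u(p)<B-t\Delta\}|\le Ce^{-ct}|\mathcal Q|$ for $t>0$.
\end{lemma}
\begin{proof}
Normalise so that $s=\Delta=1$ and $B=p_0=0$. In one variable, Jensen's formula shows that the Riesz measure $\mathfrak n$ of $u$ has mass at most $C$ in the disc of radius $3$. The Riesz decomposition and Harnack's inequality give $u(\zeta)\ge\int_{|w|<3}\log|\zeta-w|\,d\mathfrak n(w)-C$ for $|\zeta|\le2$. By Jensen's inequality, $\int_{-2}^2e^{-cu}\le C$. In two variables, apply this to each real line through $0$ and use polar coordinates. Markov's inequality finishes the proof.
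\end{proof}

\subsection{Assumptions and conventions}
The function $\Omega=\Omega_\ell$ satisfies
\begin{equation}\label{Omega}
\Omega(t)\ge t,\qquad c^{4/5}\Omega(t)\le\Omega(ct)\le c^{6/5}\Omega(t)\quad(c\ge1).
\end{equation}
The norm $\|\cdot\|_\ell$ is submultiplicative, and $\ell^{1/2}\|Z\|_\ell\le\tn Z\le\ell\|Z\|_\ell$. Hence $\tn\cdot$ is submultiplicative as well.

\begin{convention}
In \S\ref{sec-lift}, $\ell$ is a positive integer and $\omega\in\D(\kappa,\ell)$. A cocycle is \emph{admissible} if it has the form $A=Ue^Z$, where $U=e^{\vartheta\J}$ is constant, $Z$ is $\su$-valued and $\tn Z\le7$. All constants in \S\ref{sec-lift} depend on $\kappa$ only. An integer $K$ is \emph{large} if it exceeds such a constant.
\end{convention}

\section{Lifted Weyl sums and stability of the exponent}\label{sec-lift}

\subsection{Bounds on iterated Weyl sums}\label{sec-weyl}
Let $u^{a,\xi}_n=e\big(a\binom n2\omega+\xi n\big)$.

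\begin{lemma}\label{weyl}
Let $a,b$ be non-zero integers, let $\xi,\zeta\in\R$, and let $I$ be an interval of $N$ integers. Then
$$\Big|\sum_{n\in I}u_n^{a,\xi}\Big|\lesssim|a|^{3/5}\Omega(N)^{1/2},\qquad
\Big|\sum_{m,n\in I,\ m<n}u_m^{a,\xi}u_n^{b,\zeta}\Big|\lesssim(|a|+|b|)^6\,\Omega(N).$$
\end{lemma}
\begin{proof}
Call $\chi:\Z\to\R$ an $N$-bump if it is supported in an interval of length $O(N)$ and its differences of order $k=0,1,2$ are $O(N^{-k})$. Products and translates of $N$-bumps are $N$-bumps. Two summations by parts give $|\sum\chi(n)e(tn)|\lesssim N(1+N\dt t)^{-2}$. When $h$ runs over an interval of length $O(N)$, the points $ah\omega$ are $c/\Omega(|a|N)$-separated in $\T$. So, over such an interval,
\begin{equation}\label{spacing}
\sum_hN\big(1+N\dt{ah\omega+\xi}\big)^{-2}\lesssim N+\Omega(|a|N)\lesssim|a|^{6/5}\Omega(N).
\end{equation}

Restrict to $\Z$ a smooth Whitney partition of unity of the interval $(\min I-1,\max I+1)$. This gives $\mathbf 1_I=\sum_k\chi_k$, where $\chi_k$ is an $N_k$-bump. The $N_k\lesssim N$ are powers of two, each taken a bounded number of times. The supports of $\chi_k$ and $\chi_{k'}$ lie in disjoint intervals unless $N_k$ and $N_{k'}$ are comparable. By (\ref{Omega}),
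\begin{equation}\label{geom}
\sum_k\Omega(N_k)^{1/2}\lesssim\Omega(N)^{1/2}.
\end{equation}

For an $N$-bump $\chi$, (\ref{spacing}) gives
$$\Big|\sum_n\chi(n)u_n^{a,\xi}\Big|^2\le\sum_h\Big|\sum_n\chi(n+h)\chi(n)e(ah\omega n)\Big|\lesssim|a|^{6/5}\Omega(N).$$
Together with (\ref{geom}) this proves the first bound.

For the second, set $P=|a|+|b|$ and insert the partition in both variables. By (\ref{geom}) it suffices to bound the contribution of $(\chi_k,\chi_{k'})$ by $CP^6\Omega(N_k)^{1/2}\Omega(N_{k'})^{1/2}$. If the supports lie in disjoint intervals, the contribution is zero or a product of two single sums, and the bound holds. It remains to show that for two $N$-bumps $\chi,\chi'$ supported in a common interval of length $O(N)$,
$$\Sigma=\sum_{m<n}\chi(m)\chi'(n)u_m^{a,\xi}u_n^{b,\zeta}=O(P^6\Omega(N)).$$
A translation only changes $\xi$, $\zeta$ and a unimodular factor, so we may assume that this interval contains $0$.

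Suppose $a+b=0$ and put $n=m+h$. For fixed $h$ the phase is linear in $m$, with frequency $bh\omega+\xi+\zeta$. The claim follows from (\ref{spacing}).

Suppose $r=a+b\ne0$. Each $(m,n)\in\Z^2$ can be written uniquely as $m=s-bt$, $n=s+at+h$, with integers $s,t$ and $0\le h<|r|$. Fix $h$. The condition $m<n$ restricts $t$ to a half-line, and
$$am^2+bn^2=rs^2+abr\,t^2+(\text{an affine function of }s,t).$$
Thus the oscillating factor is a unimodular constant times $u_s^{r,\xi'}u_t^{abr,\zeta'}$, for some real $\xi',\zeta'$. The weight $\chi(s-bt)\chi'(s+at+h)$ is supported in $|s|\lesssim PN$, $|t|\lesssim N$. Its mixed difference in $(s,t)$ is $O(P/N^2)$, and so has $\ell^1$ norm $O(P^2)$. By the first bound, the partial sums in $s$ and in $t$ are $O(P^{6/5}\Omega(N)^{1/2})$ and $O(P^{9/5}\Omega(N)^{1/2})$. Summation by parts in both variables gives $O(P^5\Omega(N))$, and there are at most $P$ values of $h$.
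\end{proof}

\subsection{Transfer matrices on the diffusive scale}

\begin{proposition}\label{apriori}
Let $A=Ue^Z$ and $A'=Ue^{Z'}$ be admissible, let $K\ge1$ be an integer, and let $n\le2K\ell$.
\begin{enumerate}
\item On $\T^2$ we have $|A_n|\le e^{CK}$ and $|A_n-A_n'|\le e^{CK}\tn{Z-Z'}$.
\item If $K$ is large, there is a $\Z^2$-periodic matrix function $\tilde A_n$, holomorphic and bounded by $e^{CK}$ on the tube
$$|\Im x|\le\rho,\qquad|\Im y|\le\rho/(K^3\ell),$$
such that $|\tilde A_n-A_n|\le\frac14$ on $\T^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $[X]$ be the norm $\tn X$ with the weight $e^{\sqrt{|j|/\ell}}$ omitted. Consider any matrix function $X$ with $[X]\lesssim1$, and put $B=U(1+X)$. Then
\begin{equation}\label{frame}
B_n(p)=U^n(1+X_{n-1})\cdots(1+X_0),\qquad X_k=U^{-k}X(T^kp)U^k .
\end{equation}
For an interval $I\subset[0,\ell)$ define the driver and its lift by
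$$S_I=\sum_{k\in I}X_k,\qquad \mathbb S_I=\sum_{k,k'\in I,\ k<k'}X_{k'}X_k .$$
We claim that
\begin{equation}\label{rough}
|S_I|\lesssim(|I|/\ell)^{2/5},\qquad|\mathbb S_I|\lesssim(|I|/\ell)^{4/5}.
\end{equation}
We have
$$X(T^kp)=\sum_{m,j}\hat X(m,j)\,e(mx+jy)\,u_k^{m,\,my+j\omega},$$
and conjugation by $U^k$ only adds a real constant to the linear frequency of each entry. Also $\Omega(|I|)=\ell(|I|/\ell)^{4/5}$. So Lemma \ref{weyl} gives (\ref{rough}) for the terms that involve $X^\circ$ alone. Since $|\bar X|\lesssim1/\ell$, the terms that involve $\bar X$ alone are $O(|I|/\ell)$. In the mixed terms we first sum over the index carried by $X^\circ$, and obtain $O((|I|/\ell)^{7/5})$. This proves (\ref{rough}). Lemma \ref{davie} now gives $|B_k|\le C$ for $k\le\ell$, and hence $|B_n|\le e^{CK}$.

Let $B'=U(1+X')$ with $[X']\lesssim1$, and suppose $0<[X'-X]\le1$. The product $(U(1+X+z(X'-X)))_n$ is a polynomial in $z$, and it is bounded by $e^{CK}$ for $|z|\le1/[X'-X]$. The Schwarz lemma gives
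\begin{equation}\label{lip}
|B_n-B_n'|\le e^{CK}[X-X'].
\end{equation}
The same bound is trivial when $[X'-X]>1$. Taking $X=e^Z-1$ and $X'=e^{Z'}-1$ proves part 1, because $\tn\cdot$ is submultiplicative.

For part 2, let $X$ be the part of $e^Z-1$ with $|j|\le K^3\ell$, and set $\tilde A_n=B_n$. The discarded part has $[\,\cdot\,]\lesssim e^{-K^{3/2}}$, so (\ref{lip}) gives $|\tilde A_n-A_n|\le\frac14$ for large $K$. Now let $|\Im x|\le3\rho$ and $|\Im y|\le\rho/(K^3\ell)$. For the modes of $X$ we have $|e(mx+jy)|\lesssim e^{6\pi\rho|m|}$. For $I\subset[0,\ell)$, the sums in Lemma \ref{weyl} are polynomials of degree at most $\ell$ in $e(\xi)$ and in $e(\zeta)$. By the maximum principle, their bounds hold for complex $\xi,\zeta$ with the extra factors $e^{2\pi\ell|\Im\xi|}$ and $e^{2\pi\ell|\Im\zeta|}$. The mode $(m,j)$ therefore costs at most $Ce^{8\pi\rho|m|}$ in total. As $8\pi\rho<1$, the estimate (\ref{rough}) persists, and $|B_k|\le C$ at such points for $k\le\ell$. Finally, if $p$ is in the tube of the statement, then $T^kp$ is such a point for all $0\le k\le2K\ell$.
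\end{proof}

Since $A_n(T^jp)A_j(p)=A_j(T^np)A_n(p)$, it follows that for all $n,j\ge0$,
\begin{equation}\label{shift}
F_j\lesssim1+j/\ell,\qquad|F_n\circ T^j-F_n|\lesssim1+j/\ell .
\end{equation}

\subsection{Equidistribution}\label{sec-equi}
The function $F_{K\ell}$ varies in $y$ on scales below $1/\ell$. Nevertheless, the number of blocks of length $\ell$ needed to average it does not depend on $\ell$.

\begin{lemma}\label{equi}
Let $A$ be admissible, $K$ large, $n\le2K\ell$ and $N\ge K^{20}\ell$. Then, for every $p\in\T^2$,
$$\Big|\frac1N\sum_{k=0}^{N-1}F_n(T^kp)-\int F_n\Big|\lesssim1 .$$
\end{lemma}
\begin{proof}
Let $D=K^3\ell$, $s=\rho K^{-3}/100$ and $\mathcal R=[-s,s]\times[-s/D,s/D]$. Let $F^+(p)$ and $F^-(p)$ be the maximum and the minimum of $F_n$ on $p+\mathcal R$. Both lie between $0$ and $CK$.

{\bf A.} We first show that $\int(F^+-F^-)\lesssim1$. In the coordinates $(x,Dy)$, cover the torus by $O(D)$ squares of side $\rho/10$. Fix one of them, and expand the upper left entry of $\tilde A_n$ in a Taylor series at its centre. By Proposition \ref{apriori} there is a polynomial $Q$ of degree $O(K)$ which, on the doubled square, is within $\frac12$ of the upper left entry of $A_n$. Thus $\log|Q|=F_n+O(1)$ there.

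It follows that $F^+(p)-F^-(p)\lesssim1$ unless $|Q|$ is non-constant and $p+\mathcal R$ meets one of the $O(K)$ real algebraic curves $\{|Q|^2=e^t\}$, with $t\in\Z$ and $|t|\lesssim K$. Such a curve meets each line of a generic grid of mesh $s$ in $O(K)$ points. It has $O(K^2)$ connected components, because the real zero set of a polynomial of degree $k$ in two variables has at most $k(2k-1)$ components \cite{Mi}. So it meets $O(K/s+K^2)$ cells in the doubled square. The exceptional points $p$ therefore form a proportion $O(Ks^2(K/s+K^2))=O(1/K)$ of the square. This proves the claim.

{\bf B.} Let $\psi$ be a smooth probability density supported in $\mathcal R$ with $|\hat\psi(m,j)|\lesssim(1+s|m|)^{-2}(1+s|j|/D)^{-2}$. Then $F^-*\psi\le F_n\le F^+*\psi$. Put
$$w(m,j)=\frac1N\sum_{k=0}^{N-1}e\big(m\phi_k+j(y+k\omega)\big),\qquad
\mathcal E^2=\sum_{(m,j)\ne0}|\hat\psi(m,j)|^2|w(m,j)|^2 .$$
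By Cauchy--Schwarz and Parseval, the orbit average of $F^\pm*\psi$ differs from $\int F^\pm$ by $O(K\mathcal E)$.

Write $K'=N/\ell$. For $m\ne0$, Lemma \ref{weyl} gives $|w(m,j)|^2\lesssim|m|^{6/5}\ell^{-1}K'^{-4/5}$. These terms contribute to $\mathcal E^2$ at most
$$Cs^{-11/5}(D/s)\,\ell^{-1}K'^{-4/5}\lesssim K^{63/5}K'^{-4/5}.$$
For $m=0$ we have $|w(0,j)|\le1/(N\dt{j\omega})$. Separation of the points $j\omega$ gives $\sum_{0<|j|\le M}\dt{j\omega}^{-2}\lesssim\Omega(M)^2$. Summing over $M=2^tD/s$, $t\ge0$, these terms contribute at most
$$C\,\Omega(D/s)^2N^{-2}\lesssim K^{72/5}K'^{-2}.$$
Since $K'\ge K^{20}$, we obtain $K\mathcal E\lesssim1$.
\end{proof}

\subsection{The effective cocycle}
We measure exceptional sets in horizontal strips:
$$\m(\mathcal B)=\sup\big\{\ell\,|\mathcal B\cap(\T\times I)|:\ I\text{ an arc of length }1/\ell\big\}.$$
This set function is subadditive and $T$-invariant, and $|\mathcal B|\le\m(\mathcal B)$.

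\begin{lemma}\label{model}
Let $|\mu|\le\ell^{-1/2}$, $A=U\exp\Off(\mu e(x))$ and $\gamma=\ell\log\cosh|\mu|$. For large $K$ and $\iota\in\{1,2\}$,
$$\m\big\{|F_{\iota K\ell}-\iota\gamma K|>\tfrac12K^{39/40}\big\}\le K^{-160}.$$
\end{lemma}
\begin{proof}
The cocycle is admissible, since $\tn{\Off(\mu e(x))}\le2e<6$.

{\bf A.} We compute the mean by the Szeg\H o recursion, cf.\ \cite{K2}. Put $z=e(y)$ and $c_\mu=\cosh|\mu|$. In (\ref{frame}) we have $1+X_k=c_\mu(1+\Off(\tau_kz^k))$, where $\tau_k$ is $e(x)$ times a constant of modulus $\tanh|\mu|$. Write the first column of $U^{-n}A_n$ as $(a_n,z^{-n}b_n)$. Then $a_0=1$, $b_0=0$ and
$$a_{n+1}=c_\mu(a_n+\tau_nb_n),\qquad b_{n+1}=c_\mu z(\tau_n^*a_n+b_n).$$
So $a_n$ and $e(x)b_n$ are polynomials in $z$ of degree at most $n$ that do not depend on $x$, and $a_n=c_\mu^n$ at $z=0$. For $|z|\le1$ the recursion gives
$$|a_{n+1}|^2-|b_{n+1}|^2\ge|a_n|^2-|b_n|^2\ge1 .$$
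Hence $\log|a_n|$ is harmonic on the closed disc, and
\begin{equation}\label{szego}
\int_\T\log|a_n|\,dy=\gamma n/\ell,\qquad0\le F_n-\log|a_n|\le\log2 .
\end{equation}

{\bf B.} Let $N=\iota K\ell$, $K_1=\lfloor K^{1/20}\rfloor$ and $n=K_1\ell$. For $0\le r<n$, cut $[0,N)$ at the points congruent to $r$ modulo $n$. Submultiplicativity, (\ref{shift}) and an average over $r$ give $F_N\le\frac1n\sum_{k<N}F_n\circ T^k+CK_1$. By Lemma \ref{equi} and (\ref{szego}),
\begin{equation}\label{upper}
F_N\le\iota\gamma K+CK^{19/20}\quad\text{on }\T^2 .
\end{equation}

{\bf C.} By (\ref{szego}) there is a point $y_0$ at which $\log|a_N|\ge\iota\gamma K$. Let $M=\lceil K^{1/2}\rceil\ell$. By (\ref{shift}), $\log|a_N|\ge\iota\gamma K-CK^{1/2}$ at each point $y_0+j\omega$ with $0\le j\le M$.

Dirichlet's theorem gives coprime $q',q$ with $1\le q\le M$ and $|q\omega-q'|\le1/M$. Then $\Omega(q)\ge\kappa M$, so $q\ge4K^{1/3}\ell$ for large $K$. For $0\le j<q$ the point $j\omega$ is within $1/q$ of $jq'/q$. Therefore every arc of length $s=1/(K^{1/3}\ell)$ contains one of the points $y_0+j\omega$.

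As $a_N$ has degree at most $N$, the bound (\ref{upper}) holds for $\log|a_N|$ on $|\Im y|\le4s$, with an extra term $O(K^{2/3})$. Apply Lemma \ref{cartan} on each arc of length $s$, with $\Delta=CK^{19/20}$. This gives
$$\m\big\{F_N<\iota\gamma K-\tfrac12K^{39/40}\big\}\le C\exp(-cK^{1/40}).$$
Upward deviations are excluded by (\ref{upper}).
\end{proof}

\subsection{From one scale to the next}\label{sec-step}

\begin{definition}
An admissible cocycle has property $P(K,\gamma)$ if
$$\m\big\{|F_{\iota K\ell}-\iota\gamma K|>K^{39/40}\big\}\le K^{-160}\qquad\text{for }\iota=1,2 .$$
\end{definition}
For large $K$ and $0\le\gamma\le1$, this property and (\ref{shift}) imply
\begin{equation}\label{mean}
\Big|\int F_{\iota K\ell}-\iota\gamma K\Big|\le K^{39/40}+1 .
\end{equation}

\begin{proposition}\label{step}
If $K$ is large and $\gamma\in[\frac14,1]$, then $P(K,\gamma)$ implies $P(K^{20},\gamma')$ for some $\gamma'$ with $|\gamma'-\gamma|\le3K^{-1/40}$.
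\end{proposition}
\begin{proof}
Put $n=K\ell$, $K'=K^{20}$ and $\gamma'=\frac1K\int(F_{2n}-F_n)$. The bound on $\gamma'-\gamma$ follows from (\ref{mean}). Fix $\iota\in\{1,2\}$, and let $N=\iota K'\ell$ and $M=N/n=\iota K^{19}$.

{\bf A.} Let $\mathcal B$ be the union of the preimages, under $T^{t\ell}$ for $0\le t<2K'$, of the two exceptional sets in $P(K,\gamma)$. Then $\m(\mathcal B)\le4K'^{-7}$. Let $p\notin\mathcal B$. By (\ref{shift}), for every $0\le k<N$, both $|F_n(T^kp)-\gamma K|$ and $|F_{2n}(T^kp)-2\gamma K|$ are at most $K^{39/40}+C$.

So, for each $0\le r<n$, Lemma \ref{AP} applies to the matrices $A_n(T^{r+tn}p)$, $0\le t<M$, with $\Lambda=e^{K/8}$. Using (\ref{shift}) for the end terms and for the shift by $r$, we get
$$F_N(p)=\sum_{t=0}^{M-1}(F_{2n}-F_n)(T^{r+tn}p)+O(K).$$
Averaging over $r$ and applying Lemma \ref{equi} gives
\begin{equation}\label{offB}
F_N(p)=\iota\gamma'K'+O(K^{19})\qquad\text{for }p\notin\mathcal B .
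\end{equation}

{\bf B.} We extend the upper bound in (\ref{offB}) to a complex neighbourhood of the whole torus. Take $\tilde A_N$ from Proposition \ref{apriori} at scale $K'$, and let $u=\log\max(1,|\tilde A_N|)$. Use the coordinates $(z_1,z_2)=(x,K'^3\ell y)$. Then $u$ is periodic and plurisubharmonic, $0\le u\le CK'$ for $|\Im z_1|,|\Im z_2|\le\rho$, and $|u-F_N|\le1$ at real points. In each real unit square the set $\mathcal B$ has area at most $K'^3\m(\mathcal B)\le4K'^{-4}$.

Let $s=1/K'$ and suppose that $|\Im z_1|=|\Im z_2|=4s$. In each variable take the harmonic measure of the strip of width $\rho$ that contains $z_k$ and has $\R$ as one edge. Then $u(z_1,z_2)$ is at most the integral of $u$ against the product of these two measures. The product has mass $O(s)$ off $\R^2$. On $\R^2$, comparison with the Poisson kernel of the half-plane bounds its density by $Cs^{-2}\prod_k(1+|t_k-\Re z_k|^2)^{-1}$. So it gives $\mathcal B$ mass $O(K'^{-2})$. By (\ref{offB}),
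\begin{equation}\label{tube}
u(z_1,z_2)\le\iota\gamma'K'+CK^{19}.
\end{equation}
By the maximum principle in each variable, (\ref{tube}) holds whenever $|\Im z_1|,|\Im z_2|\le4s$.

{\bf C.} Every real square of side $s$ contains a point outside $\mathcal B$, because $4K'^{-4}<s^2$. By (\ref{offB}) and (\ref{tube}), Lemma \ref{cartan} applies to it with $\Delta=CK^{19}$. Such squares tile each strip in the definition of $\m$, and $K'^{39/40}=K^{19}K^{1/2}$. Hence
$$\m\big\{F_N<\iota\gamma'K'-K'^{39/40}\big\}\le C\exp(-cK^{1/2})\le K'^{-160}.$$
Upward deviations are excluded by (\ref{tube}).
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Fix a large $K_0$ such that the sequence $K_{t+1}=K_t^{20}$ satisfies $\sum_t3K_t^{-1/40}\le\delta/8$. This choice depends only on $\kappa$ and $\delta$. Let $\gamma_0=\ell\log\cosh|\mu|$. If $\epsilon$ is small, then $A$ is admissible and $|\gamma_0-\frac12|\le\delta/8$.

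Let $F_n^0$ correspond to $Z=0$. All the matrices have norm at least one. So, for small $\epsilon$, Proposition \ref{apriori} gives $|F_n-F_n^0|\le e^{CK_0}\epsilon\le1$ for $n\le2K_0\ell$. By Lemma \ref{model}, $A$ has property $P(K_0,\gamma_0)$.

Proposition \ref{step} now gives $P(K_t,\gamma_t)$ for all $t$, with $|\gamma_t-\frac12|\le\delta/4$. By (\ref{mean}), $|\ell L(A)-\frac12|\le\delta/4$. Since $1-\epsilon^2\le\ell|\mu|^2\le1$, the theorem follows. \qed

\section{Weak coupling homogenisation theorem}\label{sec-main}

We now conjugate the Schr\"odinger cocycle to the form in Theorem \ref{thmB}. At second order in $\lambda$ a quasi-periodic term appears, which can resonate with the energy. Its size is governed by
\begin{equation}\label{Gamma}
\Gamma_d(r,\xi)=\sum_jd_{j+r}d_j^*\,e(j\xi)=\int_\T\hat d(t)\,\hat d(t-\xi)^*\,e(-rt)\,dt .
\end{equation}

\begin{proposition}\label{criterion}
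For $\kappa,\delta\in(0,1)$ there is $\epsilon_1>0$ with the following property. For all $\theta,M>0$ there is $\eta>0$, and for every finitely supported $d$ with $|d|_*\le M$ there is $\lambda_0>0$, such that
$$\Big|L(2\cos\pi\beta,\lambda f)-\tfrac12\lambda^2|\hat d(\beta)|^2\Big|\le\tfrac\delta2\lambda^2|\hat d(\beta)|^2$$
whenever $0<\lambda\le\lambda_0$, $\beta\in(0,1)$ and the following conditions hold.
\begin{enumerate}
\item[(a)] $\sin\pi\beta\ge\theta$, $|\hat d(\beta)|\ge\theta$, and $\omega\in\D(\kappa,\ell)$ with $\ell=\lfloor|\lambda\hat d(\beta)|^{-2}\rfloor$.
\item[(b)] $f=f_d+g$, where $g$ is real, $\bar g=0$ and $\|g\|_1\le\eta$.
\item[(c)] $|\hat d(-\beta)|\le\epsilon_1|\hat d(\beta)|$.
\item[(d)] $|\Gamma_d(r,\beta)|\le\epsilon_1|\hat d(\beta)|^2\sin^2\pi\beta$ for every $r\in\Z$ with $\dt{r\omega-\beta}<\lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume $\eta\le1$. Errors are measured in $\|\cdot\|_1$, which dominates $\|\cdot\|_\ell$. Constants in $O_*$ depend only on $\theta$ and $M$. Constants in $O$ may also depend on $d$ and $\kappa$. Note that $\ell$ is comparable to $\lambda^{-2}$, with constants that depend only on $\theta$ and $M$. Call a term \emph{negligible} if it is $O(\lambda^2)$ and its mean in $x$ is $O(\lambda^3)$. Such a term has $\tn\cdot=O(\lambda)$.

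By (\ref{schr}) we start from $Ue^Z$, with $U=e^{\pi\beta\J}$ and $Z=\nu f\Nil$. For an $\su$-valued function $Y$ put $Y^+=U^{-1}(Y\circ T)U$. The cocycle $e^{-Y\circ T}Ue^Ze^Y=Ue^{Z'}$ has the same exponent as $Ue^Z$. If $Y$, $Y^+$ and $Z$ are $O(\lambda)$, the Baker--Campbell--Hausdorff formula shows that $Z'$ is $\su$-valued and
\begin{equation}\label{BCH}
Z'=Z+Y-Y^+-\tfrac12[Y+Y^+,Z]-\tfrac12[Y^+,Y]+O(\lambda^3).
\end{equation}
We apply this three times. Write $W=W_d$.

{\bf A.} Take $Y=\nu W\J$, so that $Y^+-Y=\nu f_d\J$. By (\ref{lie}) and (\ref{BCH}), $Z$ is replaced by
$$\nu\Off(if_d)+\nu g\Nil+\nu^2\Off(W^2\circ T-W^2)+O_*(\eta\lambda^2)+O(\lambda^3).$$

{\bf B.} Let $\mathsf S$ denote composition with $T$. Then
$$f_d=(\mathsf S-1)\sum_j\big(d_j\mathsf S^je(x)+d_j^*\mathsf S^je(-x)\big).$$
Divide these two Laurent polynomials in $\mathsf S$ by $e(-\beta)\mathsf S-1$. We obtain
$$if_d=i(e(\beta)-1)\big(\hat d(\beta)e(x)+\hat d(-\beta)^*e(-x)\big)+e(-\beta)\,v\circ T-v,$$
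where $v$ is a trigonometric polynomial. The quotient of $\mathsf S^j$ consists of $|j|$ powers of $\mathsf S$, with unimodular coefficients and exponents between $-|j|$ and $|j|$. Hence $v$ and $v\circ T$ are $O_*(1)$. Take $Y=\nu\Off(v)$. By (\ref{lie}) and (\ref{BCH}), $Z$ becomes
$$\Off\big(\mu e(x)+\mu'e(-x)\big)+\nu g\Nil+\nu^2R+O_*(\eta\lambda^2)+O(\lambda^3),$$
where
$$|\mu|=\lambda|\hat d(\beta)|,\qquad|\mu'|=\lambda|\hat d(-\beta)|,\qquad R=h\J+\Off(W^2\circ T-W^2).$$
Here $h$ is a real trigonometric polynomial whose degree and norm are $O(1)$.

{\bf C.} The term $\nu^2R^\circ$ is negligible. To compute $\bar R$, write $W=2\Re(G(y)e(x))$ with $G(y)=\sum_jd_je(jy+\binom j2\omega)$. The mean of $W^2$ is
$$2|G(y)|^2=2\sum_re\big(\tbinom r2\omega\big)\Gamma_d(r,r\omega)\,e(ry).$$
Therefore
$$\bar R=\sum_r\big(h_re(ry)\J+\Off(b_re(ry))\big),\qquad|b_r|\le4|\Gamma_d(r,r\omega)|,$$
where the sum is over $|r|=O(1)$ and $h_0$ is real. For $0<|r|=O(1)$, condition (a) gives $\dt{r\omega}\ge c\lambda^{2/5}$. So, for small $\lambda$, at most one index $r_0$ in the sum satisfies $\dt{r_0\omega-\beta}<\lambda$. If there is none, all references to $r_0$ below are to be omitted. Take
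$$Y=\nu^2\sum_{r\ne0}\frac{h_re(ry)}{e(r\omega)-1}\,\J+\nu^2\sum_{r\ne r_0}\Off\Big(\frac{b_re(ry)}{e(r\omega-\beta)-1}\Big).$$
Then $Y$ and $Y^+$ are $O(\lambda)$ and do not depend on $x$. Moreover
$$Y^+-Y=\nu^2\big(\bar R-h_0\J-\Off(b_{r_0}e(r_0y))\big)=O(\lambda^2).$$
As $\bar Z=O(\lambda^2)$, both commutators in (\ref{BCH}) are negligible. Finally, we move the constant $\nu^2h_0\J$ into $U$, at the price of an error $O(\lambda^3)$. The cocycle is now
$$e^{(\pi\beta+\nu^2h_0)\J}\exp\big(\Off(\mu e(x))+Z_1\big),$$
where, up to negligible terms,
$$Z_1=\Off(\mu'e(-x))+\nu^2\Off(b_{r_0}e(r_0y))+\nu g\Nil+O_*(\eta\lambda^2).$$

We have $\ell\le|\mu|^{-2}$, $|r_0|\le\ell$ and $\Gamma_d(r_0,r_0\omega)=\Gamma_d(r_0,\beta)+O(\lambda)$. So (b), (c) and (d) give
$$\tn{Z_1}\le11\epsilon_1+O_*(\eta)+O(\lambda).$$
Let $\epsilon$ be given by Theorem \ref{thmB}. Choose $\epsilon_1=\epsilon/20$, then $\eta$, and then $\lambda_0$, so that $\tn{Z_1}\le\epsilon$ and $|\mu|\le\epsilon$. Theorem \ref{thmB} gives the result.
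\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
{\bf Part 1.} The symmetry (\ref{sym}) replaces $(\beta,d)$ by $(1-\beta,-d)$, so we may assume $\hat d(-\beta)=0\ne\hat d(\beta)$. Choose $\kappa$ with $\omega\in\D(\kappa,\ell)$ for all $\ell$, and fix $\delta\in(0,1)$. Take $\epsilon_1$ and $\eta$ from Proposition \ref{criterion}, with $M=|d|_*$ and $\theta=\min(\sin\pi\beta,\frac12|\hat d(\beta)|)$.

Let $d'$ be the restriction of $d$ to $|j|\le j_0$. For large $j_0$, conditions (a), (b) and (c) hold for the filter $d'$ and the potential $f=f_d$. Only finitely many $r$ have $\Gamma_{d'}(r,\beta)\ne0$, and $\beta\notin\Z+\omega\Z$. So (d) holds for small $\lambda$. Thus every limit point of $\lambda^{-2}L(E,\lambda f_d)$ as $\lambda\to0$ is within $\frac\delta2|\hat d'(\beta)|^2$ of $\frac12|\hat d'(\beta)|^2$. Let $j_0\to\infty$ and then $\delta\to0$. The limit is $\frac12|\hat d(\beta)|^2$, which is the right hand side of (\ref{FP}).

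{\bf Part 2.} Let
$$\mathcal I=\{\beta\in(0,\tfrac12):\ \delta\le2\cos\pi\beta\le2-\delta\},\qquad\theta=\min\big(\tfrac14,\min_{\beta\in\mathcal I}\sin\pi\beta\big).$$
Take $\epsilon_1$ from Proposition \ref{criterion} for the pair $(\kappa\theta,\delta/3)$. Choose a smooth real function $\psi$ on $\T$ which equals $1/(2\sin\pi t)$ on $\mathcal I$ and vanishes on $-\mathcal I$.

Put $\psi(t)e^{i\alpha\cos2\pi t}$ in place of $\hat d(t)$ in the integral (\ref{Gamma}), with $\xi=\beta\in\mathcal I$. The result is an oscillatory integral with amplitude $\psi(t)\psi(t-\beta)$ and phase
$$-2\alpha\sin(\pi\beta)\sin(2\pi t-\pi\beta)-2\pi rt .$$
The circle splits into four arcs, on each of which the second or the third derivative of the phase has modulus at least $\alpha\theta$. By van der Corput's lemma the integral is $O(\alpha^{-1/3})$, uniformly in $r\in\Z$ and $\beta\in\mathcal I$.

Fix a large $\alpha$, and let $\hat d$ be a trigonometric polynomial sufficiently close to $\psi(t)e^{i\alpha\cos2\pi t}$ in the uniform norm. Then, for all $\beta\in\mathcal I$, condition (c) holds, the inequality in (d) holds for every $r$, and
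\begin{equation}\label{amp}
\big|\,2|\hat d(\beta)|\sin\pi\beta-1\big|\le\delta/10 .
\end{equation}
In particular $\frac14\le|\hat d(\beta)|\le1/\theta$, so $\theta^2/2\le\ell\lambda^2\le16$ for small $\lambda$. It follows that $\Omega_{\lambda^{-2}}\le\Omega_\ell/\theta$, and hence $\D(\kappa,\lambda^{-2})\subset\D(\kappa\theta,\ell)$. So (a) holds as well.

Since $4\sin^2\pi\beta=4-E^2$, Proposition \ref{criterion} and (\ref{amp}) give the claim for $E>0$. For $E<0$, use (\ref{sym}) and apply the same argument to $-d$ and $-f$.
\end{proof}

\begin{remark}\label{rem-example}
In (\ref{example}) we have $\hat d(\xi)=1-ie(\xi)$, so $\hat d(\frac14)=2$ and $\hat d(-\frac14)=0$. Also $\Gamma_d(r,\cdot)=0$ for $|r|\ge2$, and $\frac14\notin\Z+\omega\Z$. Hence (c) and (d) hold for all $\beta$ in a fixed neighbourhood of $\frac14$ once $\lambda$ is small. Proposition \ref{criterion} with $\delta=\frac14$ gives the lower bound stated after (\ref{example}).
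\end{remark}

\section{Appendix}
We need only one fact from rough path theory, the a priori bound for linear difference equations. The argument is of the type introduced by Davie \cite{Da}.

\begin{lemma}\label{davie}
Let $X_0,\dots,X_{\ell-1}$ be matrices, and define $S_I$ and $\mathbb S_I$ as in the proof of Proposition \ref{apriori}. Put $r_I=R(|I|/\ell)^{2/5}$, and suppose that $|S_I|\le r_I$ and $|\mathbb S_I|\le r_I^2$ for all intervals $I\subset[0,\ell)$. Then the products $\Pi_I=\prod_{k\in I}(1+X_k)$, with later factors on the left, are bounded by a constant that depends only on $R$.
\end{lemma}
\begin{proof}
Let $\mathcal R_I=\Pi_I-1-S_I-\mathbb S_I$. We show by induction on $|I|$ that $|\mathcal R_I|\le200r_I^3$ whenever $r_I\le\frac1{200}$. For $|I|\le2$ we have $\mathcal R_I=0$. Otherwise split $I$ into consecutive intervals $I_1,I_2$, each of length at most $\frac23|I|$. Put $Q_k=\mathbb S_{I_k}+\mathcal R_{I_k}$, so that $|Q_k|\le2r_I^2$. Chen's relation $\mathbb S_I=\mathbb S_{I_1}+\mathbb S_{I_2}+S_{I_2}S_{I_1}$ gives
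$$\mathcal R_I=\mathcal R_{I_1}+\mathcal R_{I_2}+S_{I_2}Q_1+Q_2S_{I_1}+Q_2Q_1 .$$
Hence $|\mathcal R_I|\le\big(200(2/3)^{1/5}+8\big)r_I^3\le200r_I^3$. In particular $|\Pi_I|\le2$ for these intervals.

If $R\ell^{-2/5}\le\frac1{200}$, every interval is a disjoint union of $C(R)$ such intervals. If not, $\ell$ is bounded in terms of $R$, and the bound $(1+R)^\ell$ suffices.
\end{proof}

\bigskip
\noindent{\bf Open Problem.} For $f=2\cos2\pi x$ the driver contains three Weyl sums of equal amplitude, with linear frequencies $y$ and $y\pm\beta$. Proposition \ref{apriori} and Lemma \ref{equi} still apply, but we have no substitute for the identity (\ref{szego}). Is there a large deviation estimate, with positive growth rate, at some scale $K\lambda^{-2}$ with $K$ large and independent of $\lambda$? The same difficulty arises for our potentials at $E=0$ and $E=\pm2$, where $\beta$ and $-\beta$ coincide modulo one.

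\end{document}
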